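# Solid partitions are flat: bounded fluctuations in four and more dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** MacMahon's formula counts order ideals in three dimensions, and the corresponding random surfaces are rough. In dimension $d\ge4$ no such formula is known, and the surfaces have been predicted to be flat. We prove this for every $d\ge4$: the uniform model has a periodic Gibbs measure whose height has exponential tails. For a uniformly random solid partition in a pyramid of size $n$, the Durfee size has bounded standard deviation on logarithmic average over $n$. The same argument shows that a uniformly random homomorphism from a domain in $\mathbb Z^D$ to $\mathbb Z$, with zero boundary values, has bounded variance for every $D\ge3$.

## 1. Introduction

An *order ideal* of a poset is a subset that contains, with any point, all smaller points. The finite ideals of $\mathbb N^d$, where $\mathbb N=\{0,1,\dots\}$, are the ordinary partitions for $d=2$, the plane partitions for $d=3$, and the solid partitions for $d=4$. View the points of an ideal as unit cubes and project the exposed faces along $\mathbf 1=(1,\dots,1)$. The result is a tiling in $\mathbb R^{d-1}$ by $d$ kinds of parallelotopes, which are lozenges when $d=3$.

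MacMahon [16] proved that the number of plane partitions in an $a\times b\times c$ box is
$$\prod_{i=1}^a\prod_{j=1}^b\prod_{k=1}^c\frac{i+j+k-1}{i+j+k-2}.$$
Ciucu [7] extends this formula, for $b=c$, to hexagons with holes. He also recalls an older way to generalize it, the passage to $d\ge4$, for which the data indicate no product formula and little is known.

We take up that direction, and ask what a random ideal looks like. For $d=3$ exact formulas show that the surface is rough: in the uniform lozenge tiling of the plane, the variance of a height difference grows like the logarithm of the distance [13]. For $d\ge4$, the elastic theory of random tilings predicts bounded fluctuations [12]; see [15, 20] for simulations. Lammers [14] proved that the surface tension is strictly convex. To our knowledge, bounded fluctuations had not been proved for solid partitions.

Write $\operatorname{rk}x=x_1+\dots+x_d$, and let $P_n=\{x\in\mathbb N^d:\operatorname{rk}x\le n\}$. The *Durfee size* $s(\pi)$ of an ideal $\pi$ is the number of its points on the main diagonal, that is, the side of the largest cube it contains. For $0<q\le1$, choose an ideal $\pi\subseteq P_n$ with probability proportional to $q^{\#(P_n\setminus\pi)}$. Let $\sigma_n(q)$ be the standard deviation of $s(\pi)$.

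**Theorem 1.1.** *Let $d\ge4$.*

(a) *Under the uniform distribution, $n/d-\mathbb E\,s(\pi)$ tends to infinity and is $O_d(\log n)$, while*
$$\sum_{n=1}^N\frac{\sigma_n(1)}{n}\le C_d\log N\qquad(N\ge2).\tag{1.1}$$

(b) *There is an absolute constant $C$ such that $\limsup_{n\to\infty}\sigma_n(q)\le C$ for all $q<1$.*

Thus the surface moves infinitely far from the top of the pyramid, yet $\sigma_n(1)\le K$ outside a set of $n$ of upper logarithmic density at most $C_d/K$. For $d=2$, by contrast, $\sigma_n(1)$ has order $\sqrt n$.

A nonempty proper ideal $I$ of $\mathbb Z^d$ has the *height function*
$$h(x)=\max\{\operatorname{rk}y:\ y\in I\cap(x+\mathbb Z\mathbf 1)\}.$$
A law on such ideals is *Gibbs* if, given $I$ outside any finite set, all completions of $I$ are equally likely. It is *periodic* if it is invariant under the translations of rank $0$.

**Theorem 1.2.** *For every $d\ge4$ there is a periodic Gibbs measure such that*
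$$\mathbb P(|h(x)|\ge dt)\le Ce^{-ct}\quad\text{for all }x\text{ and }t\ge0,\tag{1.2}$$
*with absolute constants $C,c>0$. Moreover, there are $d$ periodic ergodic Gibbs measures whose tilings have mutually singular laws, although each kind of tile has frequency $1/d$ in all of them.*

For lozenges, the tile frequencies $\frac13,\frac13,\frac13$ determine the ergodic Gibbs measure on tilings [19].

The proof also applies to another standard surface. Call a finite set $\Lambda\subset\mathbb Z^D$ an *even domain* if every vertex of its external boundary $\partial\Lambda$ has even coordinate sum. A *homomorphism* on $\Lambda$ is a function $h:\Lambda\cup\partial\Lambda\to\mathbb Z$ that vanishes on $\partial\Lambda$ and changes by $\pm1$ along each edge.

**Theorem 1.3.** *There are absolute constants $C,c>0$ such that for every $D\ge3$, every even domain $\Lambda\subset\mathbb Z^D$ and every $x\in\Lambda$, a uniformly random homomorphism on $\Lambda$ satisfies $\mathbb P(|h(x)|\ge t)\le Ce^{-ct}$.*

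Peled [18] proved flatness of this model for sufficiently large $D$. It is rough for $D=2$ [6], and as far as we know the remaining dimensions, including $D=3$, were open. For the discrete Gaussian and solid-on-solid models, flatness in three dimensions is classical; see [5].

**Remark 1.4.** We do not prove that $\sigma_n(1)$ is bounded along *all* $n$. We also make no claim about solid partitions in a box, whose boundary is not flat.

Like the factorization theorem used in [7], our method starts from mirror symmetry. What we take from it is reflection positivity [9]. The usual route from there to a variance bound is Gaussian domination [10], which is not available for our hard constraints. We use instead several families of mirrors at oblique angles. Diagonal mirrors go back to [17], and the closest precedent we know is the sliding-scale infrared bound of Aizenman and Duminil-Copin [2] for Ising-type models. Our estimate needs no transfer matrix and tolerates errors in translation invariance, so it applies in a finite region.

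Section 2 defines two families of random functions and states the main estimate, Proposition 2.4. Section 3 deduces the theorems from it. Sections 4 and 5 prove it, and Section 6 gives the heuristic behind the proof.

## 2. Two families of random functions

Let
$$Q=\{x\in\mathbb Z^4:\ x_1+x_2+x_3+x_4=0\},\qquad \|x\|=\max_i|x_i|.$$
This lattice has rank three. Its *roots* are the vectors $e_i-e_j$, $i\neq j$. For a root $\beta$ and $s\in\mathbb Z$, the reflection in the *mirror* $\langle\beta,x\rangle=s$ is
$$\theta_{\beta,s}\,x=x-(\langle\beta,x\rangle-s)\beta .$$

A random function $\xi$ on $Q$ is *mirror positive* if, for every root $\beta$ and $\theta=\theta_{\beta,0}$:

- $\xi\circ\theta$ has the same law as $\xi$;
- $\operatorname{Cov}(X(\xi),X(\xi\circ\theta))\ge0$ for every bounded function $X$ of the values on $\{\langle\beta,x\rangle\ge0\}$.

We write $\preceq$ for stochastic domination. By Strassen's theorem it can be realized by a monotone coupling.

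**The first family.** Fix $d\ge4$, $0<q\le1$ and $\rho\in\{0,\dots,d-1\}$. For $y\in\mathbb Z^d$, the *pyramid* with apex $y$ is
$$\Lambda(y)=\{x\in\mathbb Z^d:\ x\le y,\ \operatorname{rk}x\ge-\rho\},$$
and its *size* is $\operatorname{rk}y+\rho$. Let $\mu_y$ give each ideal $I$ of $\Lambda(y)$ probability proportional to $q^{\#I}$. Embed $Q$ in $\mathbb Z^d$ by appending zeros. For $I$ of law $\mu_{k\mathbf 1}$, put
$$\phi_k(x)=\#\big(I\cap(x+\mathbb Z\mathbf 1)\big),\qquad x\in Q.$$
The map $x\mapsto k\mathbf 1-x$ sends $\Lambda(k\mathbf 1)\setminus I$ to the random ideal $\pi$ of Theorem 1.1, with $n=dk+\rho$. Under it,
$$s(\pi)=k+1-\phi_k(0).\tag{2.1}$$

**The second family.** Fix $D\ge3$ and $M\ge1$. On an even domain, choose $h$ uniformly among the homomorphisms with $|h|\le M$. Extend $|h|$ outside the domain by its smallest values, $0$ at even vertices and $1$ at odd ones. Embed $Q$ in the even sublattice of $\mathbb Z^D$ by
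$$x\mapsto(x_1+x_2,\ x_1+x_3,\ x_1+x_4,\ 0,\dots,0).$$
This is a Euclidean isometry. It takes roots to vectors $\pm e_i\pm e_j$, and the image of $x$ has $\ell^1$ norm $2\|x\|$. Let $\phi_k$ be the restriction of $|h|$ to $Q$ for the domain $\Lambda_k=\{v:\|v\|_1<2k\}$.

We use the FKG inequality [8]: if a positive weight on a finite distributive lattice satisfies $w(u\vee u')w(u\wedge u')\ge w(u)w(u')$, then increasing functions are nonnegatively correlated. In the next lemma, the *configuration* is $I$ in the first model and $|h|$ in the second.

**Lemma 2.1.** *Let $\Lambda'\subseteq\Lambda$ be two pyramids or two even domains. Given the configuration on $\Lambda$ outside $\Lambda'$, the configuration inside $\Lambda'$ dominates that of the model on $\Lambda'$.*

*Proof.* The weight $q^{\#I}$ satisfies the FKG condition with equality.

For the second model we follow [4]. A configuration $u=|h|$ has weight $2^{\kappa(u)}$, where $\kappa(u)$ counts the components of $\{u>0\}$ in $\Lambda$. This is the number of components of the multigraph on the odd vertices in which each even vertex with $u>0$ joins all its neighbors. The edge sets for $u\vee u'$ and $u\wedge u'$ are the union and intersection of those for $u$ and $u'$. The number of components is supermodular in the edge set, so the FKG condition holds.

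In either model, the law inside $\Lambda'$ given the smallest outside configuration is that of the model on $\Lambda'$. Apply FKG on the sublattice where the outside configuration is either the smallest one or the given one. $\square$

Call a sequence $(\phi_k)_{k\ge0}$ of nonnegative random functions on $Q$, each of them bounded, *admissible* if it has the following properties.

- **(A1)** $|\phi_k(x)-\phi_k(y)|\le2\|x-y\|$.
- **(A2)** Each $\phi_k$ is mirror positive.
- **(A3)** If $\|z\|\le r\le k$, then $\phi_{k-r}\preceq\phi_k(\cdot+z)\preceq\phi_{k+r}$.
- **(A4)** If $\|x\|+j\le k$ and $\|x-y\|>3j$, then the conditional law of $\phi_k(x)$ given $\phi_k(y)$ dominates the law of $\phi_j(0)$.

**Lemma 2.2.** *Both families are admissible.*

*Proof.* In the first model, (A1) follows from $y-\|x-y\|\mathbf 1\le x$. In the second it follows from the formula for the $\ell^1$ norm.

For (A2), note that each mirror through the origin is a symmetry of the region. The constraints are imposed along edges, which in the first model are the pairs $x,x+e_l$. An edge changes $\langle\beta,\cdot\rangle$ by at most $1$, so no edge joins the two open sides of the mirror. Given $I$, respectively $h$, on the mirror, the two sides are therefore independent, with reflected laws. Each line $x+\mathbb Z\mathbf 1$ is parallel to the mirror. Hence the required covariance is the variance of a conditional expectation.

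Property (A3) follows from Lemma 2.1 and the inclusions
$$\Lambda((k-r)\mathbf 1)\subseteq\Lambda(k\mathbf 1-z)\subseteq\Lambda((k+r)\mathbf 1),\qquad \Lambda_{k-r}\subseteq\Lambda_k-z\subseteq\Lambda_{k+r}.$$

For (A4), apply Lemma 2.1 with $\Lambda'=\Lambda(x+j\mathbf 1)$ or $\Lambda'=x+\Lambda_j$. In the second case $y\notin\Lambda'$. In the first, $\Lambda'$ misses $y+\mathbb Z\mathbf 1$, because $\max_i(y_i-x_i)\ge\|y-x\|/3>j$. $\square$

The next fact is a case of Sheffield's log-concavity principle [19].

**Lemma 2.3.** *The law of $\phi_k(0)$ in the first model, and that of $h(0)/2$ in the second, are log-concave and supported on intervals of integers.*

*Proof.* Encode an ideal by the vector $u$ of its numbers of points on the lines $x+\mathbb Z\mathbf 1$ meeting the pyramid. Encode a homomorphism by $u=\lfloor h/2\rfloor$. In both models, if $u$ and $u'$ are allowed, then so are $(u-1)\vee u'$ and $u\wedge(u'+1)$. These have sum $u+u'$, so the product of the two weights is unchanged.

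If $u(0)=j>i=u'(0)$, the new vectors have values $j-1$ and $i+1$ at $0$. Thus the support is an interval. The four functions theorem [1], applied to the pairs $(u-1,u')$, gives $p_{j+1}p_{j-1}\le p_j^2$ for the point probabilities $p_j$. $\square$

For an admissible family put $m_k=\mathbb E\phi_k(0)$. By (A3), this is nondecreasing in $k$. Let $a_k$ be a median of $\phi_k(0)$, taken to be an integer in our two families.

**Proposition 2.4.** *There is an absolute constant $C$ with the following property. For every admissible family there are numbers $K_k\ge1$ such that*
$$\mathbb P\big(|\phi_k(0)-a_k|\ge K_k\big)\le\frac14,\tag{2.2}$$
$$\sum_{k=1}^N\frac{K_k}{k}\le C\big(\log(N+1)+m_{2N}\big)\qquad(N\ge1).\tag{2.3}$$

In particular, if $m_k$ is bounded, then $\liminf K_k\le C$, whatever the bound on $m_k$ may be.

## 3. Reduction to Proposition 2.4

**Lemma 3.1.** *Let $X$ have a log-concave law on an interval of integers. If $K\ge1$ and $\mathbb P(|X-a|\ge K)\le1/4$, then $\mathbb P(|X-a|\ge t)\le Ce^{-ct/K}$.*

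*Proof.* Some integer $i\in(a-K,a+K)$ has $p_i\ge1/(4K)$. Some integer $i'\in[a+K,a+5K]$ has $p_{i'}\le1/(12K)$. Log-concavity gives $p_l\le p_{i'}3^{-(l-i')/(6K)}$ for $l\ge i'$. Sum over $l$, and argue likewise on the other side. $\square$

*Proof of Theorem 1.3.* Consider the second family. Since $m_k\le M$, there are arbitrarily large $k$ for which (2.2) holds with $K_k$ replaced by an absolute constant $K$. Fix such a $k$.

The law of $h(0)/2$ is symmetric and log-concave, so $\mathbb P(h(0)=2i)$ is nonincreasing in $|i|$. Suppose $a_k>K$. Then some even $j>a_k-K$ has $\mathbb P(|h(0)|=j)\ge3/(8K)$. The same bound holds for every even number in $(0,j]$, so $j\le16K/3$. Thus $a_k\le7K$ in all cases, and $\mathbb P(|h(0)|\ge8K)\le1/4$. Lemma 3.1 gives exponential tails with absolute constants.

By Lemma 2.1 the same tail bound holds for every even domain, since each is contained in some such $\Lambda_k$. For a fixed domain, the restriction $|h|\le M$ is void when $M$ is large. Translating proves the theorem at even vertices, and the value at an odd vertex differs by $1$ from that at a neighbor. $\square$

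We turn to the first family, writing $m_k(q)$ for $m_k$. Let $Z_n(q)$ be the total weight of the ideals of a pyramid of size $n$. Such an ideal is determined by $(n+1)^{d-2}$ two-dimensional slices, each bounded by a lattice path. Hence
$$1\le Z_n(q)\le Z_n(1)\le4^{(n+1)^{d-1}}.\tag{3.1}$$

By Lemma 2.1, $\mu_y$ increases to a limit $\nu_q$ as all coordinates of $y$ tend to infinity. This limit is periodic. Let $\phi(0)$ be the number of points of $I$ on $\mathbb Z\mathbf 1$ under $\nu_q$, and let $m(q)=\lim_k m_k(q)$ be its mean. Call the points of rank $-\rho$ *bottom points*. Let $\varepsilon_j$ be the $\nu_q$-probability that a given point of rank $j-\rho$ is not in $I$.

**Lemma 3.2.** *For $q<1$ we have $m(q)<\infty$ and $\varepsilon_0\ge1-q$. For each fixed $j$, $\varepsilon_j\to0$ as $q\to1$.*

*Proof.* The entropy of $\mu_{k\mathbf 1}$ is $\log Z_n(q)+\log(1/q)\,\mathbb E\#I$, and it is at most $\log Z_n(1)$. So $\mathbb E\#I=O(k^{d-1})$ for fixed $q$ and $d$. By Lemma 2.1, each of the lines $x+\mathbb Z\mathbf 1$ with $\operatorname{rk}x=0$ and $\max|x_i|\le k/2$ contributes at least $m_{\lfloor k/2\rfloor}(q)$ to this mean. The number of these lines has order $k^{d-1}$, so $m(q)<\infty$.

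A pyramid of size $n$ has $b_n=\binom{n+d-1}{d-1}$ bottom points. Deleting them leaves a copy of the pyramid of size $n-1$. Also $Z_{n-1}\le Z_n$, since $\Lambda(y-e_1)$ is an ideal of $\Lambda(y)$. By FKG,
$$\prod_{x\text{ bottom}}\mu_y(x\in I)\le\mu_y(\text{all bottom points lie in }I)=q^{b_n}\frac{Z_{n-1}}{Z_n}\le q^{b_n}.$$
Every factor on the left is at least $q/(1+q)$. As $n\to\infty$, all but $o(b_n)$ of the factors are $1-\varepsilon_0+o(1)$. Therefore $1-\varepsilon_0\le q$.

Next, choose a random ideal $I'$ of the pyramid with its bottom deleted. Let $F$ be the number of bottom points not covered by a point of $I'$. Summing over the choices on the bottom and using Jensen's inequality gives
$$\frac{Z_n}{Z_{n-1}}=q^{b_n}\,\mathbb E\,(1+1/q)^F\ge q^{b_n}2^{\mathbb EF}.$$
A bottom point has at most $d$ covers, each absent from $I'$ with probability at least $\varepsilon_0$. By FKG, $\mathbb EF\ge\varepsilon_0^d\,b_n$. If $q\,2^{\varepsilon_0^d}>1$, then $\log Z_n$ grows like $n^d$, contrary to (3.1). Hence $\varepsilon_0^d\le\log_2(1/q)$, which tends to $0$.

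Finally, let $x$ be a bottom point. If $x+je_i\notin I$ for all $i$, then the points of $I$ that are $\ge x$ lie in a cube with $j^d$ points. Deleting them does not decrease the weight, and this map is at most $2^{j^d}$-to-one. Using FKG and passing to the limit, we get $\varepsilon_0\ge2^{-j^d}\varepsilon_j^d$. $\square$

*Proof of Theorem 1.1.* Fix $\rho$, and first let $q<1$. Since $m_k(q)$ is bounded, $K_k$ is below an absolute constant for infinitely many $k$. Along a subsequence of these, $a_k$ is a fixed integer $a(q)$. Lemmas 2.3 and 3.1 give, in the limit,
$$\nu_q\big(|\phi(0)-a(q)|\ge t\big)\le Ce^{-ct}\tag{3.2}$$
with absolute constants. The first two moments of $\phi_k(0)$ increase to those of $\phi(0)$. With (2.1), this proves (b).

The origin lies above a bottom point, so $\nu_q(\phi(0)=0)\ge\varepsilon_0\ge1-q$. Comparing with (3.2) yields
$$m(q)\le C\log\frac2{1-q}.$$
Take $q=1-1/(2\#\Lambda(k\mathbf 1))$. All weights $q^{\#I}$ then lie in $[\frac12,1]$, so
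$$m_k(1)\le2m_k(q)\le2m(q)\le C_d\log(k+2).\tag{3.3}$$
On the other hand, FKG gives $m_k(1)\ge m_k(q)$ for every $q$, and $m(q)\to\infty$ as $q\to1$ by Lemma 3.2. Thus $m_k(1)\to\infty$. By (2.1), the statements about the mean follow.

Now apply Proposition 2.4 with $q=1$. Lemmas 2.3 and 3.1 give $\sigma_{dk+\rho}(1)\le CK_k$. Combining (2.3) with (3.3) and summing over $\rho$ proves (1.1). $\square$

*Proof of Theorem 1.2.* Take $\rho=0$. By Lemma 3.2 and (3.2), $a(q)\to\infty$ as $q\to1$. Sample $I$ from $\nu_q$, add all points of negative rank, and translate by $-a(q)\mathbf 1$. Let $\nu$ be a weak limit point of the resulting laws as $q\to1$. It is periodic.

The events $\{h(0)\ge dt\}=\{t\mathbf 1\in I\}$, $t\in\mathbb Z$, are local. So (3.2) passes to the limit, and gives (1.2) at $x=0$. Modulo $\mathbb Z\mathbf 1$ and translations of rank $0$, every point is equivalent to some $e_1+\dots+e_j$. Such a point lies between $0$ and $\mathbf 1$, so its height is within $d$ of $h(0)$. This proves (1.2).

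The conditional law of $I$ on a finite set depends only on the states of the adjacent points, and gives each completion weight $q^{\#I}$. Any fixed finite set eventually lies above the added points. Hence $\nu$ is Gibbs.

Choose an ergodic component $\nu'$ of $\nu$ under which the heights are integrable. It is again Gibbs [11, Chapter 14]. We have $h(x+e_i)-h(x)\in\{1,1-d\}$, and the second value occurs precisely at tiles of the $i$th kind. These increments average to zero, so each kind has frequency $1/d$.

Under $\nu'$ the spatial average $\bar h$ of the height is a constant. A tiling determines its ideal up to $\mathbb Z\mathbf 1$, so it determines $\bar h$ modulo $d$. Translating the ideal by $e_1$ adds $1$ to $\bar h$. The translates of $\nu'$ by $0,e_1,\dots,(d-1)e_1$ therefore give mutually singular laws on tilings. $\square$

## 4. Recurrences for the variance of averages

In this section and the next, all implied constants are absolute.

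Let $\xi$ be a mirror positive function with $|\xi|\le1$, and put $\Gamma(x,y)=\operatorname{Cov}(\xi(x),\xi(y))$. We measure the failure of translation invariance by
$$\eta(R)=\max_{\|x\|,\|y\|,\|z\|\le R}|\Gamma(x+z,y+z)-\Gamma(x,y)|.$$

Write a finitely supported function on $Q$ as a Laurent polynomial $f=\sum f(x)T^x$. Thus multiplication is convolution, and $T^x$ is translation by $x$. Put $\xi(f)=\sum f(x)\xi(x)$, and define
$$g(x)=\tfrac12\big(\Gamma(0,x)+\Gamma(0,-x)\big),\qquad [f,f']=\sum_{x,y}f(x)f'(y)\,g(y-x),\qquad[f]=[f,f].$$
This form is symmetric, is invariant under all translations and all $\theta_{\beta,s}$, and satisfies $|[f,f']|\le\|f\|_1\|f'\|_1$. For $\|x\|,\|y\|\le R$ we have $|g(y-x)-\Gamma(x,y)|\le\eta(R)$.

Let $L\ge2$ be a power of $2$. In Lemmas 4.1 and 4.2, every polynomial has $\|f\|_1=O(1)$ and exponents of norm $O(L)$, and every mirror has $s=O(L)$. Put $\eta=\eta(C_1L)$, with $C_1$ a sufficiently large absolute constant. Then
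$$[f]=\operatorname{Var}\xi(f)+O(\eta)\ge-O(\eta),\tag{4.1}$$
$$[\theta f,f]\ge-O(\eta)\quad\text{if }f\text{ is supported on one closed side of the mirror of }\theta.\tag{4.2}$$
To obtain (4.2) for $\theta=\theta_{\beta,s}$, choose a root $\beta'$ with $\langle\beta,\beta'\rangle=1$. Translation by $-s\beta'$ moves the mirror to the origin, where mirror positivity applies.

Fix the roots
$$\alpha=e_1-e_2,\qquad\beta_1=e_1-e_3,\qquad\beta_2=e_1-e_4.$$
The plane lattice $Q_0=Q\cap\alpha^\perp$ has the basis $\gamma_1=e_4-e_3$, $\gamma_2=e_1+e_2-2e_3$. Put
$$w=(1-T^{2\beta_1})(1-T^{2\beta_2}).$$

**Lemma 4.1.** *For $x\in Q_0$ with $\|x\|=O(L)$,*
$$|[w,T^xw]|=O\big((1+\|x\|)^{-2}+L^2\eta\big).$$

*Proof.* Let $\beta$ be a root, and write $U=T^\beta$ and $\theta_s=\theta_{\beta,s}$. We first show that if $v$ is supported on $\{\langle\beta,\cdot\rangle\ge\ell\}$, where $1\le\ell=O(L)$, then
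$$[\theta_0(1-U)v,\ (1-U)v]\le O(\ell^{-2}+\ell^2\eta).\tag{4.3}$$

Put $c_s=[\theta_{-s}v,v]$. Since $\theta_{-s}U=U^{-1}\theta_{-s}=\theta_{-s-1}$,
$$A_s:=[\theta_{-s}(1-U)v,\ (1-U)v]=c_s-2c_{s+1}+c_{s+2}.$$
In the same way,
$$A_s-2A_{s+1}+A_{s+2}=[\theta_{-s}(1-U)^2v,\ (1-U)^2v].$$
By (4.2), the last quantity is at least $-O(\eta)$ for $-\ell\le s\le\ell$. Hence $A_0\le\frac12(A_s+A_{-s})+O(\ell^2\eta)$ for $|s|\le\ell$. Average this with the weights $(\ell-|s|)/\ell^2$, which sum to $1$. The sum telescopes to
$$A_0\le\frac{c_{1-\ell}-2c_1+c_{1+\ell}}{\ell^2}+O(\ell^2\eta).$$
As $c_s=O(1)$, this is (4.3). By translation, the same bound holds at any mirror, with $\ell$ measured from that mirror.

Now write $x=(x_1,x_1,x_3,x_4)$. We have $\langle\beta_1,x\rangle=x_1-x_3$ and $\langle\beta_2,x\rangle=x_1-x_4$, and their sum is $4x_1$. So some $\beta\in\{\pm\beta_1,\pm\beta_2\}$ has
$$t:=\langle\beta,x\rangle\ge\tfrac23\|x\|.$$
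The lemma is trivial for bounded $t$, so assume $t$ is large.

Let $\theta=\theta_{\beta,\lfloor t/2\rfloor}$, $f_1=\theta w$ and $f_2=T^xw$. The polynomial $w$ is divisible by $1-T^\beta$. Each $f_i$ therefore has the form $(1-T^\beta)v$, with $v$ supported at least $t/2-O(1)$ levels beyond the mirror. Applying (4.2) to $f_1\pm f_2$ gives
$$2|[w,T^xw]|=2|[\theta f_1,f_2]|\le[\theta f_1,f_1]+[\theta f_2,f_2]+O(\eta).$$
Now use (4.3). $\square$

Define the averages
$$A_L^\gamma=\frac1L\sum_{i=0}^{L-1}T^{i\gamma},\qquad S=A_L^{\gamma_1}A_L^{\gamma_2}.$$

**Lemma 4.2.** *We have*
$$\operatorname{Var}\xi\big(S(1-T^{L\alpha})\big)=O\big(L^{-1}\log L+L^3\eta\big).$$

*Proof.* We have $[Sw]=\sum_{x\in Q_0}p(x)[w,T^xw]$, where $p$ is a probability distribution supported on $\|x\|=O(L)$ with $p(x)\le L^{-2}$. Since $Q_0$ has rank two, Lemma 4.1 gives
$$[Sw]=O(\delta),\qquad\text{where }\delta=L^{-2}\log L+L^2\eta.$$

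The vectors $2\beta_i-\alpha$ lie in $Q_0$, so $\|S(T^{2\beta_i}-T^\alpha)\|_1=O(1/L)$. Hence
$$\|Sw-S(1-T^\alpha)^2\|_1=O(1/L).$$
By (4.1), $[f+f']\le2[f]+2[f']+O(\eta)$. It follows that $[S(1-T^\alpha)^2]=O(\delta)$.

Put $f_t=S(1-T^{t\alpha})$ and $\theta=\theta_{\alpha,0}$. Then $f_t$ is supported on one side of the mirror, and $\theta f_t=S(1-T^{-t\alpha})$. We use the identities
$$f_1+\theta f_1=-T^{-\alpha}S(1-T^\alpha)^2,\qquad f_t-\theta f_t=T^{-t\alpha}f_{2t}.$$
By (4.2), the first gives
$$2[f_1]\le[f_1+\theta f_1]+O(\eta)=O(\delta).$$
The second gives the recurrence
$$[f_{2t}]=2[f_t]-2[\theta f_t,f_t]\le2[f_t]+O(\eta).\tag{4.4}$$
Iterating, $[f_L]\le L[f_1]+O(L\eta)=O(L\delta)$. Apply (4.1). $\square$

When $\eta=0$, the recurrence (4.4) is the inequality behind Ball's Markov type $2$ for Hilbert space [3].

Permuting coordinates gives Lemma 4.2 for every root $\alpha$. Let $\mathcal G$ be the set of all coordinate permutations of $\gamma_1$ and $\gamma_2$, and define the block averages
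$$B_r=\prod_{\gamma\in\mathcal G}A_r^\gamma.$$
Each $B_r$ is a probability distribution supported on $\|x\|=O(r)$. Its values are at most $r^{-3}$, since $\mathcal G$ contains three independent vectors. Write $\operatorname{sd}$ for standard deviation.

**Lemma 4.3.** *There is an absolute power of two $C_0$ such that, for every power of two $r\ge2$, the support of $B_r$ lies in $\|x\|\le C_0r$ and*
$$\operatorname{sd}\,\xi(B_r-B_{2r})=O\big(r^{-2/5}+\eta(C_0r)^{1/10}\big).$$

*Proof.* Now put $\eta=\eta(C_0r)$, with $C_0$ large. Write $r=NL$, where $N$ and $L\ge2$ are powers of $2$. The function $x\mapsto\xi(Nx)$ is mirror positive, so Lemma 4.2 applies to it. For
$$f=A_L^{N\gamma_1}A_L^{N\gamma_2}(1-T^{r\alpha})$$
we obtain
$$\operatorname{sd}\,\xi(f)=O\big((L^{-1}\log L+L^3\eta)^{1/2}\big).\tag{4.5}$$
Translating $f$ by a vector of norm $O(r)$ changes the variance by $O(\eta)$, so (4.5) holds for these translates too.

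Because $A_r^\gamma=A_N^\gamma A_L^{N\gamma}$, the polynomial $B_r(1-T^{r\alpha})$ is an average of such translates. By the triangle inequality, (4.5) holds for it and for its translates by $O(r)$. The same is true for every root in place of $\alpha$.

Next,
$$B_{2r}=B_r\prod_{\gamma\in\mathcal G}\frac{1+T^{r\gamma}}2 .$$
So $B_r-B_{2r}$ is an average of polynomials $B_r(1-T^{rz})$ with $\|z\|=O(1)$. Writing $z$ as a sum of $O(1)$ roots expresses each of these as a sum of $O(1)$ of the translates just considered. Thus (4.5) holds for $B_r-B_{2r}$.

The lemma is trivial if $\eta>1/16$. Otherwise take $L$ to be the largest power of $2$ not exceeding $\min(r,\eta^{-1/4})$. Then $L^3\eta\le\eta^{1/4}$, and $L^{-1}\log L=O(L^{-4/5})=O(r^{-4/5}+\eta^{1/5})$. $\square$

## 5. Proof of Proposition 2.4

Let $r_0\ge2$ be an absolute power of $2$, to be chosen below. The implied constants in (5.2)–(5.5) do not depend on it.

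For $k$ below any absolute bound, we may take $K_k=8m_k+1$. Indeed, Markov's inequality gives $a_k\le2m_k$, and then (2.2). These $k$ contribute $O(1+m_{2N})$ to (2.3). So assume $k$ is large.

Let $r_1$ be the largest power of $2$ with $4C_0r_1\le k$, and put $j=r_1/r_0\ge2$. Define
$$\Delta_k=(m_{2k}-m_j)+\sum_{r}\Big(\frac kr\Big)^{1/2}(m_{k+r}-m_{k-r}),\tag{5.1}$$
where the sum is over the powers of two $r\le k/2$. For $K\ge1$, put
$$G(t)=\max\Big(-1,\min\Big(1,\frac{t-a_k}K\Big)\Big),\qquad\xi(x)=G(\phi_k(x)).$$
Then $\xi$ is mirror positive and $|\xi|\le1$. We estimate the three parts of
$$\xi(0)=\big(\xi(0)-\xi(B_{r_0})\big)+\sum_{r_0\le r<r_1}\xi(B_r-B_{2r})+\xi(B_{r_1}),$$
where $r$ runs over powers of $2$.

**Small scales.** By (A1),
$$|\xi(0)-\xi(B_{r_0})|=O(r_0/K).\tag{5.2}$$

**Intermediate scales.** Let $2R\le k$ and $\|z\|\le R$. By (A3), both $\phi_k$ and $\phi_k(\cdot+z)$ lie between $\phi_{k-R}$ and $\phi_{k+R}$. Couple each of them monotonically with $\phi_{k+R}$. At a point $x$ with $\|x\|\le R$, the expected difference in either coupling is at most
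$$\mathbb E\phi_{k+R}(x)-\mathbb E\phi_{k-R}(x)\le m_{k+2R}-m_{k-2R},$$
again by (A3).

The function $G$ is $1/K$-Lipschitz. Changing one of two variables bounded by $1$ changes their covariance by at most twice the $L^1$ distance. Therefore
$$\eta(R)\le\frac8K\,(m_{k+2R}-m_{k-2R}).$$
For $r\le r_1$, definition (5.1) now gives $\eta(C_0r)=O\big((r/k)^{1/2}\Delta_k/K\big)$. Lemma 4.3 and two geometric series yield
$$\sum_{r_0\le r<r_1}\operatorname{sd}\,\xi(B_r-B_{2r})=O\big(r_0^{-2/5}+(\Delta_k/K)^{1/10}\big).\tag{5.3}$$

**The largest scale.** Let $x,y$ be in the support of $B_{r_1}$, with $\|x-y\|>3j$. Then $\|x\|+j\le k$. By (A4),
$$Y=\mathbb E[\xi(x)\mid\phi_k(y)]-\mathbb E\,G(\phi_j(0))\ge0.$$
Since $\phi_j(0)\preceq\phi_k(x)\preceq\phi_{2k}(0)$, we have $\mathbb EY\le(m_{2k}-m_j)/K$. Consequently
$$\Gamma(x,y)=\mathbb E\big[Y\,(\xi(y)-\mathbb E\xi(y))\big]\le2\Delta_k/K.$$
The remaining pairs $(x,y)$ have total weight $O(j^3/r_1^3)=O(r_0^{-3})$ under $B_{r_1}\times B_{r_1}$. Hence
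$$\operatorname{Var}\xi(B_{r_1})=O\big(r_0^{-3}+\Delta_k/K\big).\tag{5.4}$$

**Choice of the parameters.** If $K\ge\Delta_k$, then (5.2)–(5.4) give
$$\operatorname{sd}\,\xi(0)=O\big(r_0^{-2/5}+r_0/K+(\Delta_k/K)^{1/10}\big).\tag{5.5}$$
Fix $r_0$ so that the first term contributes at most $1/8$. Then take $K=K_k=C_2(1+\Delta_k)$, with $C_2$ a sufficiently large absolute constant. This makes $\operatorname{sd}\,\xi(0)\le1/4$.

Let $\xi'$ be an independent copy of $\xi(0)$. Since $a_k$ is a median, each of the events $\xi'\le0$ and $\xi'\ge0$ has probability at least $1/2$. Thus
$$\frac1{16}\ge\operatorname{Var}\xi(0)=\frac12\,\mathbb E(\xi(0)-\xi')^2\ge\frac14\,\mathbb P(|\xi(0)|=1),$$
which is (2.2).

It remains to bound $\sum_{k\le N}\Delta_k/k$. Expand this sum in the nonnegative increments $m_{i+1}-m_i$, where $1\le i<2N$.

The first term of (5.1) contains the $i$th increment only if $j\le i<2k$. Since $j$ is at least a constant times $k$, these $k$ are comparable to $i$. Their total coefficient is $O(1)$.

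The term of (5.1) indexed by $r$ contains the $i$th increment only if $k-r\le i<k+r$. This allows at most $2r$ values of $k$, all comparable to $i$, and forces $r\le i$. The total coefficient from these terms is
$$O\Big(\sum_{r\le i}r\,(ir)^{-1/2}\Big)=O(1),$$
since $r$ runs over powers of $2$.

Therefore $\sum_{k\le N}\Delta_k/k=O(m_{2N})$, and (2.3) follows. $\square$

## 6. The guessing of the threshold

This section is heuristic and is not used above.

Suppose a surface lies over a $D$-dimensional lattice, so that $D=d-1$ for ideals of $\mathbb Z^d$. Average its height over a piece of a mirror of side $L$, and ask how this average changes as the mirror is displaced. If the $L^{D-1}$ local slopes are nearly uncorrelated, one step changes it by a quantity of variance $L^{1-D}$. Reflection positivity makes consecutive changes negatively correlated, so $L$ steps give variance at most $L^{2-D}$. The sum of these bounds over dyadic scales converges exactly when $D\ge3$, that is, when $d\ge4$.

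The difficulty is the assumption about the local slopes, and one family of mirrors cannot justify it. For example, let $h(x)=S_1(x_1)+S_2(x_2)+S_3(x_3)$, with independent simple random walks $S_i$. This is a homomorphism on $\mathbb Z^3$ whose increments are reflection positive in the coordinate planes. Yet it is rough, because its slope across such a plane is the same everywhere on the plane.

Oblique mirrors rule this out. Two distant points of one mirror are separated by another mirror, and positivity in the second makes suitable differences at the two points decorrelate. This is Lemma 4.1. After averaging over the first mirror, those oblique differences become differences across it, which is the step taken in Lemma 4.2.
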